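\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\D{\mathcal{D}}
\def\HH{\mathcal{H}}
\def\Y{\mathcal{Y}}
\def\A{\mathcal{A}}
\def\h{\mathfrak{h}}
\def\bt{\beta^{(2)}}

\title{Hyperplanes, $\ell^2$-Invariants and Relative Hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a group $G$ acting properly and cocompactly on a CAT(0) cube complex is hyperbolic relative to its maximal one-ended subgroups with vanishing first $\ell^2$-Betti number, and that $\bt_1(G)$ is minus the Euler characteristic of the resulting pair. Hence $\bt_1(G)$ is an integer when $G$ is torsion free, which answers Atiyah's question in degree one for all such groups, special or not. We also show that a compact non-positively curved square complex with non-positive immersions has vanishing second $\ell^2$-Betti number, and we give a formula for the first $\ell^2$-Betti number of every right-angled Coxeter group.
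\end{abstract}

\maketitle

This article concerns the geometry which a positive first $\ell^2$-Betti number forces on a group. We look for a decomposition, in the spirit of Stallings' theorem, that accounts for the exact value of this number. We find one for every \emph{cubulated} group, by which we mean a group acting properly and cocompactly on a CAT(0) cube complex.

The model is the theory of ends. By the theorems of Stallings \cite{stallings} and Dunwoody \cite{dunwoody}, an infinite finitely presented group $G$ is the fundamental group of a finite graph of groups in which the edge groups are finite and the vertex groups have at most one end. The group is hyperbolic relative to the one-ended vertex groups. If these have vanishing first $\ell^2$-Betti number, then $\bt_1(G)$ is a rational number that can be read off from the orders of the finite pieces. This says nothing about one-ended groups with $\bt_1>0$. Such groups are plentiful, and some of them, like the hyperbolic triangle groups, do not split at all.

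Peterson and Thom \cite{PT} found a substitute for the vertex groups. Their cocycle argument places any infinite subgroup $H$ with $\bt_1(H)<\bt_1(G)$ inside a proper almost malnormal subgroup of $G$. Kar and Niblo \cite{KN} used this to turn relative ends into splittings. Their examples are Coxeter groups, whose relative ends come from hyperplanes in a cube complex, and they bound $\bt_1$ from below by counting generators and relations. Two questions are left over. What do these almost malnormal subgroups look like? And is there always a count which gives $\bt_1(G)$ exactly?

The first question has received partial answers in terms of negative curvature. Osin \cite{osin} showed that a finitely presented group with $\bt_1>0$ which maps onto $\Z$ is acylindrically hyperbolic. For cubulated groups, rank rigidity \cite{CS} supplies contracting elements. Conclusions of this kind also hold for many groups with $\bt_1=0$, so they cannot detect its value. Our main theorem answers both questions for cubulated groups. We call a subgroup \emph{convex cocompact} if it acts cocompactly on a convex subcomplex, and we write $\chi$ for the orbifold Euler characteristic.

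\begin{theorem}\label{main}
Let $G$ be an infinite cubulated group. There are one-ended convex cocompact subgroups $P_1,\dots,P_r$, where $r\geq 0$, such that $\bt_1(P_i)=0$ for each $i$ and the following hold.
\begin{enumerate}
\item $G$ is hyperbolic relative to $P_1,\dots,P_r$.
\item $\bt_1(G)=\sum_i\chi(P_i)-\chi(G)$.
\item $\bt_k(G)=\sum_i\bt_k(P_i)$ for all $k\geq 2$, and the pair $(G,\{P_i\})$ has cohomological dimension at most $2$ over $\R$.
\item Every infinite subgroup $H\leq G$ with $\bt_1(H)=0$ is either virtually cyclic or conjugate into some $P_i$.
\end{enumerate}
\end{theorem}

By (4) the $P_i$ are canonical up to conjugacy. If $\bt_1(G)>0$ they are proper subgroups, so a cubulated group with positive first $\ell^2$-Betti number is non-trivially relatively hyperbolic.

Formula (2) bears on a question going back to Atiyah \cite{atiyah}. The Atiyah conjecture predicts that the denominators of $\ell^2$-Betti numbers are governed by the orders of finite subgroups, provided those orders are bounded; see \cite[Chapter 10]{luck}. Schreve \cite{schreve} proved it for virtually compact special groups, a class which contains the hyperbolic cubulated groups by Agol's theorem \cite{agol}. A general cubulated group is far from special and may even be simple \cite{BM}. We know of no earlier integrality theorem covering the whole class.

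\begin{theorem}\label{integral}
Let $G$ be a cubulated group and let $M$ be the least common multiple of the orders of its finite subgroups. Then $\bt_1(G)\in\frac1M\Z$. In particular, $\bt_1(G)$ is an integer if $G$ is torsion free.
\end{theorem}

In dimension two this controls all the $\ell^2$-Betti numbers. Recall that a $2$-complex $K$ has \emph{non-positive immersions} if every compact connected complex immersed in $K$ is simply connected or has non-positive Euler characteristic. Wise conjectured that an aspherical complex with this property has vanishing second $\ell^2$-Betti number; see \cite{wise} and \cite{JL}. We confirm this for square complexes.

\begin{corollary}\label{squares}
Let $K$ be a compact connected non-positively curved square complex and let $G=\pi_1(K)$. All the $\ell^2$-Betti numbers of $G$ are integers. Moreover, $\bt_2(G)>0$ if and only if there is a local isometry $K'\to K$ with $K'$ compact and connected, $\pi_1(K')$ infinite and $\chi(K')>0$. In particular $\bt_2(G)=0$ if $K$ has non-positive immersions.
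\end{corollary}

We also obtain a splitting theorem which assumes nothing about finite quotients.

\begin{corollary}\label{splitting}
Let $G$ be an infinite torsion free cubulated group and let $r$ be as in Theorem \ref{main}. If $\bt_1(G)\geq r$ then $G$ maps onto $\Z$, and so splits as an HNN extension over a finitely generated subgroup.
\end{corollary}

\noindent\textbf{Coxeter groups.} Let $W$ be a right-angled Coxeter group with defining graph on the finite vertex set $S$. For $T\subseteq S$ the special subgroup $W_T$ has Euler characteristic $\sum_\sigma(-1/2)^{|\sigma|}$, summed over the cliques $\sigma\subseteq T$, the empty one included. The $\ell^2$-Betti numbers of these groups have been much studied since the work of Davis and Okun \cite{DO}. In degree one we can now give a formula.

\begin{corollary}\label{coxeter}
If $W$ is infinite then
\[\bt_1(W)=\sum_T\chi(W_T)-\chi(W),\]
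where $T$ runs over the subsets of $S$ which are maximal subject to $W_T$ being one-ended with $\bt_1(W_T)=0$. Equivalently, $\bt_1(W)$ is the largest value of $\sum_{T\in\mathcal Q}\chi(W_T)-\chi(W)$, taken over those families $\mathcal Q$ of subsets of $S$ for which each $W_T$ is infinite and the pair $(W,\{W_T\}_{T\in\mathcal Q})$ has cohomological dimension at most $2$ over $\R$.
\end{corollary}

For instance, suppose that the defining graph has no triangles, $v\geq3$ vertices and $e$ edges, and that any $k\geq3$ vertices span at most $2k-4$ edges. Each $W_T$ in the first formula has $\chi(W_T)\leq 0$ by this hypothesis, while $\chi(W_T)=\bt_2(W_T)\geq0$. So $\bt_1(W)=(2v-4-e)/4$. This example and the virtually special case of Corollary \ref{squares} are close to the work of Fisher, Linton and S\'anchez-Peralta on coherent RFRS groups \cite{FLS}, and we claim no priority for them.

\medskip

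The proof treats the cube complex as an electrical network. Short-circuiting a sparse random set of hyperplanes changes $\bt_1$ only slightly, but it joins any two regions which are crossed by many common hyperplanes. This lets us assemble the regions which functions of finite energy cannot separate into a locally finite family, at a small cost in dimension. The Euler characteristic of what remains is then close to $-\bt_1(G)$, and since it has bounded denominator the cost must in fact be zero.

Several of the ingredients are borrowed. The description of $\bt_1$ by Dirichlet functions is standard; see \cite{BV}. Random subspaces and their dimensions are used as in the work of Gaboriau \cite{gaboriau} and Peterson and Thom \cite{PT}. Identifying the boundary points which $\ell^p$-cocycles fail to separate is an idea developed for hyperbolic groups by Bourdon and Kleiner \cite{BK}. Section \ref{infinity} follows a principle familiar from the work of Pansu \cite{pansu}, that an ample supply of classes in degree one forces vanishing in higher degrees. Hyperplanes are essential to our argument, and we do not know whether Theorems \ref{main} and \ref{integral} extend to all groups with a finite classifying space.

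Section \ref{dirichlet} fixes notation and recalls what we need about cube complexes and von Neumann dimension. In section \ref{leaves} we construct the peripheral subcomplexes, and in section \ref{infinity} we compute cohomology relative to them. The theorems and their corollaries are proved in section \ref{proofs}.

\section{Cube complexes and Dirichlet functions}\label{dirichlet}

From now on $G$ is an infinite group acting properly and cocompactly on a CAT(0) cube complex $X$. We write $V$ for the vertex set, with the path metric of the $1$-skeleton, and $\HH$ for the set of hyperplanes. Half-spaces and convex subcomplexes are regarded as subsets of $V$. So is the \emph{carrier} of a hyperplane, which consists of the vertices of the cubes through which it passes.

A hyperplane \emph{crosses} a set $L\subseteq V$ if it separates two vertices of $L$, and $\HH(L)$ denotes the set of such hyperplanes. This set is unchanged if $L$ is replaced by its convex hull, and it is infinite if $L$ is infinite. A \emph{flat rectangle} is an isometrically embedded copy of a grid $[0,a]\times[0,b]$ in the $1$-skeleton. The following facts are standard; see for instance \cite{survey}.

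\begin{proposition}\label{basics}
Let $C$ and $C'$ be non-empty convex sets.
\begin{enumerate}
\item Finitely many convex sets which meet pairwise have a common vertex.
\item Each vertex $x$ has a unique nearest vertex $\pi_C(x)$ in $C$. Any convex set which contains $x$ and meets $C$ contains $\pi_C(x)$.
\item Every hyperplane crossing a shortest path from $C$ to $C'$ separates $C$ from $C'$.
\item The set $\pi_C(C')$ is convex, and $\HH(\pi_C(C'))=\HH(C)\cap\HH(C')$. There is an isometrically embedded product $\pi_C(C')\times[0,d(C,C')]$ with one end in $C$ and the other in $C'$.
\end{enumerate}
\end{proposition}

For a finite convex set $C$, let $\A(C)$ be the finite set of half-spaces which are disjoint from $C$ but contain a neighbour of a vertex of $C$. By (3), every convex set disjoint from $C$ lies in a member of $\A(C)$.

It is convenient to work with simplicial complexes. For convex $U\subseteq V$, let $U^\Delta$ be the complex whose simplices are the subsets of $U$ lying in a single cube. By the nerve theorem it is homotopy equivalent to the cube complex spanned by $U$, so it is contractible if $U$ is non-empty.

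\begin{definition}
Let $\Y$ be a $G$-invariant family of infinite convex sets such that each vertex lies in only finitely many of them. The complex $\widehat X$ is obtained from $V^\Delta$ by attaching, for each $Y\in\Y$, a cone over $Y^\Delta$ with apex $v_Y$. For convex $U$, we let $\widehat U$ be the full subcomplex of $\widehat X$ spanned by $U$ and those $v_Y$ with $Y\subseteq U$.
\end{definition}

Thus $\widehat U\cap\widehat{U'}=\widehat{U\cap U'}$, and $\widehat U$ is contractible if $U$ is non-empty. By cocompactness $\Y$ falls into finitely many orbits, and each $Y\in\Y$ has a cocompact stabiliser. Every simplex of $\widehat X$ other than an apex has finite stabiliser and is a face of boundedly many simplices.

A real function $f$ on the vertices of a complex is a \emph{Dirichlet function} if its coboundary $\delta f$ is square summable. We write $\D$ and $\widehat\D$ for the spaces of Dirichlet functions on $V^\Delta$ and $\widehat X$ modulo constants. By means of $\delta$ they become closed invariant subspaces of the square summable functions on oriented edges, and they have finite von Neumann dimension. Since $V^\Delta$ is contractible and infinite,
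\begin{equation}\label{dimD}
\bt_1(G)=\dim\D-\dim\ell^2(V).
\end{equation}
A Dirichlet function $f$ on $\widehat X$ satisfies $f(x)\to f(v_Y)$ as $x$ tends to infinity in $Y$.

We will also need random subspaces. Let $G$ act on a probability space $\Omega$ preserving the measure, and let $I$ be a $G$-set with finite stabilisers and finitely many orbits. A \emph{random submodule} of $\ell^2(I)$ is a measurable equivariant family $H=(H_\omega)_{\omega\in\Omega}$ of closed subspaces. Writing $\Pi_H$ for the orthogonal projection and $1_i$ for the indicator function of $i$, we put
\[\dim H=\sum_{i\in G\backslash I}\frac{1}{|G_i|}\,\mathbb E\,\langle\Pi_H1_i,1_i\rangle .\]
This is von Neumann dimension over $L^\infty(\Omega)\rtimes G$, and it has the usual properties; see \cite[Chapters 1 and 6]{luck} and \cite{gaboriau}. It is continuous along increasing and decreasing sequences. Nested submodules of equal dimension agree almost surely. If $\Lambda$ is a measurable equivariant family of uniformly bounded operators defined on $H$, then
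\[\dim H=\dim\ker\Lambda+\dim\overline{\Lambda H}.\]
Finally, if $H$ is supported on a random subset of $I$ which contains each $i$ with probability at most $t$, then $\dim H\leq t\,|G\backslash I|$.

The next lemma allows us to apply the rank formula to families of differences.

\begin{lemma}\label{weights}
Let $i\mapsto o_i$ be an equivariant map from $I$ to $V$. There are constants $c(m)>0$, for $m\geq0$, with the following property. Suppose that for each $i\in I$ we are given an integer $m_i\geq 0$ and vertices $x_i,y_i$ within distance $m_i$ of $o_i$. Then for all $f\in\D$,
\[\sum_i c(m_i)^2\,|f(x_i)-f(y_i)|^2\leq 2\|\delta f\|^2 .\]
\end{lemma}

\begin{proof}
Choose $N_m\geq1$ so that every ball of radius $m$ contains at most $N_m$ edges, and every edge lies in the ball of radius $m$ about $o_i$ for at most $N_m$ indices $i$. By the Cauchy--Schwarz inequality, $\sum_{m_i=m}|f(x_i)-f(y_i)|^2\leq N_m^2\|\delta f\|^2$. Take $c(m)=2^{-m}/N_m$.
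\end{proof}

\section{Short-circuiting hyperplanes}\label{leaves}

The purpose of this section is to prove the following.

\begin{proposition}\label{family}
For every $\eta>0$ there is a $G$-invariant family $\Y$ of infinite convex sets, called \emph{leaves}, with these properties.
\begin{enumerate}
\item Each vertex lies in finitely many leaves.
\item There is a constant $R$ such that at most $R$ hyperplanes cross any two distinct leaves, and every flat rectangle with both sides at least $R$ lies in a leaf.
\item $\dim\widehat\D\geq\dim\D-\eta$.
\item Let $L\subseteq V$ be an infinite set contained in no leaf. Then there are half-spaces $A,A'$ bounded by members of $\HH(L)$, and a Dirichlet function $\psi$ on $\widehat X$ with values in $[0,1]$, such that $\psi=0$ at all vertices outside $\widehat A$ and $\psi=1$ at all vertices outside $\widehat{A'}$.
\end{enumerate}
\end{proposition}

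Given $\omega\subseteq\HH$ and $\tau\subseteq\HH\times\HH$, let $\D(\omega,\tau)$ be the closed subspace of $\D$ defined by two conditions:
\begin{itemize}
\item for each $\h\in\omega$ the function $f$ is constant on the carrier of $\h$, with value $f(\h)$, say;
\item $f(\h)=f(\h')$ whenever $\h,\h'\in\omega$ and $(\h,\h')\in\tau$.
\end{itemize}
The first condition already gives $f(\h)=f(\h')$ when $\h,\h'\in\omega$ cross each other.

Fix $0<\varepsilon<1$ and an integer $n\geq1$, and put $q=(1-\varepsilon)^n$. Let $\omega_1$ and $\omega_2$ be independent random subsets of $\HH$, each of which contains every hyperplane independently with probability $\varepsilon$. For $G$-invariant $\tau$ we set
\[a(\tau)=\dim\D(\omega_1,\tau),\qquad b(\tau)=\dim\D(\omega_1\cup\omega_2,\tau).\]
The space $\D(\omega_1\cup\omega_2,\emptyset)$ is the kernel of the map which restricts $\delta f$ to the edges in the carriers of members of $\omega_1\cup\omega_2$. Each edge lies in boundedly many carriers, so
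\begin{equation}\label{sparse}
b(\emptyset)\geq\dim\D-\kappa\varepsilon
\end{equation}
for a constant $\kappa$ depending only on $G$ and $X$.

Say that a $G$-invariant relation $\tau$ is \emph{admissible} if
\[b(\emptyset)-b(\tau)\leq q\,\bigl(a(\emptyset)-a(\tau)\bigr).\]
The empty relation is admissible. As $\HH$ is countable, the union of a chain of relations is the union of an increasing sequence of them. By continuity of dimension, the union of a chain of admissible relations is therefore admissible. Using Zorn's lemma we fix a maximal admissible relation $\tau$. From \eqref{sparse} we get
\begin{equation}\label{cost}
a(\tau)\geq b(\tau)\geq(1-q)\dim\D-\kappa\varepsilon .
\end{equation}

\begin{lemma}\label{saturated}
If $(\h,\h')\notin\tau$, then with positive probability $\h,\h'\in\omega_1$ and there is $f\in\D(\omega_1,\tau)$ with $f(\h)\neq f(\h')$.
\end{lemma}

\begin{proof}
Suppose that this event is null, and let $\tau'$ be the union of $\tau$ with the orbit of $(\h,\h')$. Then $a(\tau')=a(\tau)$.

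The law of $\omega_1\cup\{\h,\h'\}$ is absolutely continuous with respect to the law of $\omega_1$. So almost surely $f(\h)=f(\h')$ for every $f\in\D(\omega_1\cup\{\h,\h'\},\tau)$. This space contains $\D(\omega_1\cup\omega_2,\tau)$ whenever $\h,\h'\in\omega_1\cup\omega_2$. The same holds for each translate of the pair, so $b(\tau')=b(\tau)$. Thus $\tau'$ is admissible, which contradicts maximality.
\end{proof}

Call a set $L\subseteq V$ \emph{rigid} if $\HH(L)\times\HH(L)\subseteq\tau$. By Lemma \ref{saturated}, $L$ is rigid if and only if, almost surely, each $f\in\D(\omega_1,\tau)$ takes a single value on $\omega_1\cap\HH(L)$. If $L$ is infinite and rigid, then almost surely $\omega_1\cap\HH(L)$ is non-empty, and we write $f(L)$ for this value.

The next lemma is the heart of the argument.

\begin{lemma}\label{merge}
Let $L$ and $L'$ be infinite rigid sets with a common vertex. If at least $n$ hyperplanes cross both, then $L\cup L'$ is rigid.
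\end{lemma}

\begin{proof}
We have $\HH(L\cup L')=\HH(L)\cup\HH(L')$. Let $\tau'$ be the union of $\tau$ with all translates of $\HH(L\cup L')\times\HH(L\cup L')$. It is enough to show that $\tau'$ is admissible.

Fix a vertex $o$. For $g\in G$, let $m_g$ be the least $m$ such that the ball of radius $m$ about $go$ meets both the carrier of a member of $\omega_1\cap\HH(gL)$ and the carrier of a member of $\omega_1\cap\HH(gL')$. Almost surely every $m_g$ is finite. By Lemma \ref{weights} the formula
\[(\Lambda f)(g)=c(m_g)\bigl(f(gL)-f(gL')\bigr)\]
defines an equivariant family of uniformly bounded operators $\Lambda:\D(\omega_1,\tau)\to\ell^2(G)$, which depends only on $\omega_1$. The kernel of $\Lambda$ is $\D(\omega_1,\tau')$. The kernel of its restriction to $\D(\omega_1\cup\omega_2,\tau)$ is $\D(\omega_1\cup\omega_2,\tau')$. Let $H$ be the closure of the image of $\Lambda$, and let $H'\subseteq H$ be the closure of the image of the restriction. Then
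\[\dim H=a(\tau)-a(\tau'),\qquad \dim H'=b(\tau)-b(\tau').\]

Let $B$ be the event that no member of $\omega_2$ crosses both $L$ and $L'$. It has probability at most $q$. Outside $B$ there is $\h\in\omega_2$ with $f(L)=f(\h)=f(L')$ for every $f\in\D(\omega_1\cup\omega_2,\tau)$, and so every element of $H'$ vanishes at the identity $e\in G$. On $B$ we simply use $H'\subseteq H$. Hence
\[\langle\Pi_{H'}1_e,1_e\rangle\leq \mathbf 1_B\,\langle\Pi_H1_e,1_e\rangle .\]
The two factors on the right are independent, since $B$ depends only on $\omega_2$ and $H$ only on $\omega_1$. Taking expectations gives
\[b(\tau)-b(\tau')\leq q\,\bigl(a(\tau)-a(\tau')\bigr).\]
Adding this to the inequality for $\tau$ shows that $\tau'$ is admissible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{family}]
Choose $\varepsilon$, and then $n$, so that \eqref{cost} gives $a(\tau)\geq\dim\D-\eta$. Let $\Y$ be the family of maximal infinite rigid sets. The union of a chain of rigid sets is rigid, so every infinite rigid set lies in a leaf. The convex hull of a rigid set is rigid, so leaves are convex.

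(1) By Lemma \ref{merge}, a geodesic of length $n$ lies in at most one leaf. A leaf containing a vertex $x$ contains one of the finitely many geodesics of length $n$ which start at $x$. This proves (1). In particular $\Y$ is countable.

(2) We first claim that, for some $R_0\geq n$, every $n\times n$ square inside a flat rectangle with both sides at least $R_0$ lies in a leaf. If not, there are rectangles with both sides tending to infinity, each containing such a square which lies in no leaf. After translating and passing to a subsequence, the squares all coincide and the rectangles converge to a product $L$ of two infinite intervals. Now $\HH(L)$ is the union of two infinite families, and each member of one family crosses each member of the other. Almost surely $\omega_1$ meets both families, so $L$ is rigid. Hence $L$ lies in a leaf, a contradiction. This proves the claim. Neighbouring squares in a rectangle share a geodesic of length $n$, so the whole rectangle lies in one leaf.

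Next let $Y\neq Y'$ be leaves, and suppose that $\HH(Y)\cap\HH(Y')$ is infinite. Almost surely it contains some $\h\in\omega_1$. Any member of $\HH(Y\cup Y')$ crosses $Y$, or crosses $Y'$, or separates $Y$ from $Y'$, in which case it crosses $\h$. So each $f\in\D(\omega_1,\tau)$ takes the value $f(\h)$ on all of $\omega_1\cap\HH(Y\cup Y')$. Then $Y\cup Y'$ is rigid, contrary to maximality. Thus $\HH(Y)\cap\HH(Y')$ is finite.

It remains to make this bound uniform. By (1) there are only finitely many orbits of pairs of leaves at distance less than $R_0$. If $d(Y,Y')\geq R_0$ then $\pi_Y(Y')$ has diameter less than $R_0$. For otherwise Proposition \ref{basics}(4) provides a flat rectangle with sides at least $R_0$, and the leaf containing it shares a geodesic of length $n$ with each of $Y$ and $Y'$. The number of hyperplanes crossing a set of diameter less than $R_0$ is bounded, and (2) follows.

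(3) Almost surely, every $f\in\D(\omega_1,\tau)$ extends to the vertices of $\widehat X$ by the rule $f(v_Y)=f(Y)$. Let $I$ be the set of pairs $(x,Y)$ with $x\in Y\in\Y$. Let $m_{x,Y}$ be the distance from $x$ to the nearest carrier of a member of $\omega_1\cap\HH(Y)$, and put
\[\D_m=\{f\in\D(\omega_1,\tau): f(x)=f(Y)\text{ whenever }m_{x,Y}>m\}.\]
By Lemma \ref{weights}, $\D_m$ is the kernel of a bounded operator from $\D(\omega_1,\tau)$ to $\ell^2(I)$ whose image is supported on the pairs with $m_{x,Y}>m$. For a given pair, the probability of this inequality tends to $0$ as $m\to\infty$. Hence $\dim\D_m\to a(\tau)$, and almost surely the increasing union $\bigcup_m\D_m$ is dense in $\D(\omega_1,\tau)$.

Applying Lemma \ref{weights} to the pairs with $m_{x,Y}\leq m$, we see that the extension of each $f\in\D_m$ is a Dirichlet function on $\widehat X$, and that extension is a bounded injective map $\D_m\to\widehat\D$. So $\dim\widehat\D\geq a(\tau)\geq\dim\D-\eta$.

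(4) The set $L$ is not rigid, so there are $\h,\h'\in\HH(L)$ with $(\h,\h')\notin\tau$. By Lemma \ref{saturated} and the density just proved, we can choose a value of $\omega_1$ containing $\h$ and $\h'$, and a function $f\in\bigcup_m\D_m$ with $f(\h)=0$ and $f(\h')=1$. We regard $f$ as a Dirichlet function on $\widehat X$ and truncate it to $[0,1]$. It takes the value $0$ at $v_Y$ whenever $\h$ crosses $Y$, and the value $1$ at $v_Y$ whenever $\h'$ crosses $Y$.

The carriers of $\h$ and $\h'$ are disjoint. Let $A$ be the side of $\h$ which contains the carrier of $\h'$, and let $A'$ be the side of $\h'$ which contains the carrier of $\h$. Then $A\cup A'=V$. No leaf is crossed by both hyperplanes, so every vertex of $\widehat X$ lies in $\widehat A$ or in $\widehat{A'}$. Define $\psi$ to be $0$ outside $\widehat A$, to be $1$ outside $\widehat{A'}$, and to be $f$ on $\widehat A\cap\widehat{A'}$.

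Suppose that an edge has one end in $\widehat A$ and its other end $z$ outside. Then $z$ either lies in the carrier of $\h$ or is the apex of a leaf crossed by $\h$, so $f(z)=0=\psi(z)$. The corresponding statement holds for $A'$. Therefore, on each edge, $\psi$ is either constant or equal to $f$ at both ends. So $\psi$ is a Dirichlet function.
\end{proof}

\section{Cohomology at infinity}\label{infinity}

In this section $\Y$ is a family as in Proposition \ref{family}. Let $C^*_c$ be the complex of finitely supported real simplicial cochains on $\widehat X$ which vanish on the apexes, and let $C^*_{(2)}$ be its $\ell^2$-completion. We write $\widehat\beta_k$ for the dimension of the reduced cohomology of $C^*_{(2)}$ in degree $k$. We will show that $\widehat\beta_k=0$ for $k\geq2$, by means of a partition of unity at infinity made of Dirichlet functions.

Let $p$ be a non-principal ultrafilter on $V$. Say that $p$ is \emph{deep} in a convex set $U$ if there is a Dirichlet function $\psi$ on $\widehat X$, with values in $[0,1]$, which vanishes outside $\widehat U$ and satisfies $\lim_p\psi>0$. In that case $U\in p$. The convex sets in which $p$ is deep are closed under enlargement. They are also closed under finite intersections, since the minimum of two Dirichlet functions is a Dirichlet function.

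\begin{lemma}\label{deep}
Let $C$ be a non-empty finite convex set. Either $p$ is deep in some member of $\A(C)$, or there is a leaf $Y$ meeting $C$ such that $p$ is deep in every half-space containing $Y$.
\end{lemma}

\begin{proof}
Suppose that the first alternative fails. Then every half-space in which $p$ is deep meets $C$. Let $L$ be the intersection of all these half-spaces, with $L=V$ if there are none.

As $C$ is finite, there is $o\in C$ such that $\pi_C(x)=o$ for $p$-almost all $x$. By Proposition \ref{basics}(2) we have $o\in L$. Spheres are finite, so for each $m$ some vertex at distance $m$ from $o$ lies on a geodesic from $o$ to $x$ for $p$-almost all $x$. This vertex belongs to $L$ by convexity. Hence $L$ is infinite.

If $L$ lay in no leaf, we could take $A$, $A'$ and $\psi$ as in Proposition \ref{family}(4). One of $\psi$ and $1-\psi$ has positive limit along $p$, so $p$ would be deep in $A$ or in $A'$. This is impossible, as neither contains $L$. So $L$ lies in a leaf $Y$, which meets $C$.

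Let $B$ be a half-space containing $Y$, and let $(z,z')$ be the first edge of a shortest path from $L$ to $V\setminus B$. Since $z'\notin L$, there is a half-space $B'$ in which $p$ is deep and which contains $z$ but not $z'$. It is bounded by the hyperplane dual to this edge, so $B'\subseteq B$ by Proposition \ref{basics}(3). Hence $p$ is deep in $B$.
\end{proof}

\begin{proposition}\label{vanishing}
We have $H^k(C^*_c)=0$ for $k\geq3$, and every cocycle in $C^2_c$ is the coboundary of an element of $C^1_{(2)}$.
\end{proposition}

\begin{proof}
Let $c\in C^k_c$ be a cocycle, with $k\geq2$. Choose a non-empty finite convex set $C$ containing every vertex of $V$ which occurs in a simplex of the support of $c$. Put $\A=\A(C)$, and let $\Y_C$ be the finite set of leaves which meet $C$.

\smallskip
\emph{Step 1: a neighbourhood of infinity.} For $Y\in\Y_C$, consider the two complexes
\[\bigcup(A\cap Y)^\Delta\ \subseteq\ \bigcup\widehat A,\]
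where both unions are over those $A\in\A$ which meet $Y$. In each of these covers the non-empty intersections are contractible, and by Proposition \ref{basics}(1) the two covers have the same nerve. So the inclusion is a homotopy equivalence. Let $Z_Y$ be the union of the larger complex with the cone from $v_Y$ over the smaller one. Then $Z_Y$ is contractible. Put
\[Z=\bigcup_{A\in\A}\widehat A\ \cup\bigcup_{Y\in\Y_C}Z_Y .\]
Every cube and every leaf disjoint from $C$ lies in a member of $\A$. It follows that $Z$ contains all the apexes and all but finitely many simplices of $\widehat X$. Since $Z$ has no vertex in $C$, the cocycle $c$ vanishes on $Z$. As $\widehat X$ is contractible, $c=\delta\alpha$ for a cochain $\alpha$ of arbitrary support, and $\alpha$ restricts to a cocycle on $Z$.

\smallskip
\emph{Step 2: a partition of unity.} By Proposition \ref{family}(2), we can choose a finite convex set $C'\supseteq C$ which is crossed by every hyperplane crossing two distinct members of $\Y_C$. For $Y\in\Y_C$, let $U_Y$ be the complement of the union of those members of $\A\cup\A(C')$ which miss $Y$. This is a finite intersection of half-spaces containing $Y$, and it has two further properties:
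\begin{enumerate}
\item[(a)] if $A\in\A$ meets $U_Y$ then $A$ meets $Y$;
\item[(b)] $U_Y\cap U_{Y'}\subseteq C'$ for distinct $Y,Y'\in\Y_C$.
\end{enumerate}
To see (b), note that a vertex outside $C'$ lies in a member of $\A(C')$. The hyperplane bounding this half-space does not cross $C'$, so the half-space cannot meet both $Y$ and $Y'$.

Let $J$ be the finite set $\A\sqcup\Y_C$, and write $U_A=A$ for $A\in\A$. By Lemma \ref{deep}, each non-principal ultrafilter is deep in some $U_j$. These ultrafilters form a compact space, so finitely many functions suffice to witness this. Adding and rescaling them, we obtain Dirichlet functions $\psi_j\geq0$ on $\widehat X$, for $j\in J$, such that $\psi_j$ vanishes outside $\widehat{U_j}$ and $\max_j\psi_j\geq1$ on $V\setminus F$, for some finite set $F$ with $C'\subseteq F\subseteq V$. Taking limits along leaves shows that $\max_j\psi_j\geq1$ at every apex as well.

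For a simplex $\sigma$, let $o(\sigma)$ be the largest oscillation of any $\psi_j$ on the vertices of $\sigma$. Each edge lies in boundedly many simplices, so
\begin{equation}\label{summable}
\sum_\sigma o(\sigma)^2<\infty .
\end{equation}
Let $Z'$ be the subcomplex of $Z$ consisting of the simplices $\sigma$ which have no vertex in $F$ and satisfy $o(\sigma)<\frac12$. It too omits only finitely many simplices of $\widehat X$.

\smallskip
\emph{Step 3: passing to the nerve.} Let $N$ be the simplicial complex whose simplices are the non-empty sets $s\subseteq J$ such that $s$ contains at most one leaf and the members of $s$ meet pairwise. Put $\Theta(s)=Z_Y$ if $s$ contains the leaf $Y$, and $\Theta(s)=\bigcup_{A\in s}\widehat A$ if $s$ contains no leaf. Each $\Theta(s)$ is a contractible subcomplex of $Z$, and it increases with $s$. The acyclic carrier theorem \cite[\S13]{munkres} gives an augmentation preserving chain map $\iota:C_*(N)\to C_*(Z)$ carried by $\Theta$. Let $\nu=\alpha\circ\iota$, which is a $(k-1)$-cocycle on $N$.

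Order the set $J$. For $t\in[\frac12,1]^J$ and a vertex $z$ of $Z'$, let $\lambda_t(z)$ be the first $j$ with $\psi_j(z)\geq t_j$. If $\sigma$ is a simplex of $Z'$ and $j\in\lambda_t(\sigma)$, then $\psi_j$ is positive at every vertex of $\sigma$, so $\sigma$ lies in $\widehat{U_j}$. Together with (a) and (b), this shows that $\lambda_t$ is a simplicial map from $Z'$ to $N$.

We claim that $\sigma$ lies in $\Theta(\lambda_t(\sigma))$. This is clear if $\lambda_t(\sigma)$ contains a half-space, so suppose that $\lambda_t(\sigma)=\{Y\}$. If $\sigma$ lies in some $\widehat A$, then $A$ meets $Y$ by (a), and so $\sigma$ lies in $Z_Y$. Otherwise $\sigma$ is a simplex of some $Z_{Y'}$ containing $v_{Y'}$. Then $Y'\subseteq U_Y\cap U_{Y'}$, and $Y'=Y$ by (b). This proves the claim.

The chain map $\iota\circ(\lambda_t)_*$ and the inclusion $C_*(Z')\to C_*(Z)$ are now both carried by $\sigma\mapsto\Theta(\lambda_t(\sigma))$, so they are chain homotopic. Hence $\alpha-\lambda_t^*\nu=\delta\zeta_t$ on $Z'$ for some cochain $\zeta_t$. Extend $\lambda_t^*\nu$ and $\zeta_t$ by zero to $\widehat X$. Let $E\subseteq C_c^{k-1}$ be the finite dimensional space of $(k-1)$-cochains which vanish on $Z'$. Then $\alpha-\lambda_t^*\nu-\delta\zeta_t\in E$, and therefore
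\begin{equation}\label{represent}
c-\delta(\lambda_t^*\nu)\in\delta E\qquad\text{for every }t .
\end{equation}

\smallskip
\emph{Step 4: random thresholds.} Choose $t$ uniformly at random. If $\lambda_t$ is not constant on $\sigma$, then some $t_j$ lies between the least and the greatest value of $\psi_j$ on $\sigma$. This has probability at most $2|J|\,o(\sigma)$. If $\lambda_t$ takes at least three values on $\sigma$, then the same happens for two different indices, namely the two smallest of these values. This has probability at most $4|J|^2o(\sigma)^2$.

Suppose that $k\geq3$. By \eqref{summable} and the Borel--Cantelli lemma, there is a $t$ for which only finitely many simplices receive three or more values. For this $t$ the cochain $\lambda_t^*\nu$, which has degree at least $2$, is finitely supported. So $c\in\delta C_c^{k-1}$ by \eqref{represent}.

Suppose that $k=2$. The average $\theta=\mathbb E\,\lambda_t^*\nu$ satisfies $|\theta(\sigma)|\leq2|J|\,\|\nu\|_\infty\,o(\sigma)$ on each edge $\sigma$, so $\theta\in C^1_{(2)}$. Averaging \eqref{represent} gives $c\in\delta(\theta+E)$.
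\end{proof}

\begin{corollary}\label{relative}
We have $\widehat\beta_k=0$ for all $k\geq2$.
\end{corollary}

\begin{proof}
The complex $C^*_c$ is a bounded complex of finitely generated projective $\R G$-modules which is exact in degrees at least $3$, so it splits in those degrees. That is, there are module maps $h:C_c^{k+1}\to C^k_c$, for $k\geq2$, such that $\delta h+h\delta=1$ in degrees at least $3$. These maps are bounded for the $\ell^2$-norm and so extend to $C^*_{(2)}$. This gives $\widehat\beta_k=0$ for $k\geq3$.

Let $z\in C^2_{(2)}$ be a cocycle, and let $z_i\in C^2_c$ converge to $z$. The cochains $(1-h\delta)z_i$ are finitely supported cocycles, and they also converge to $z$. By Proposition \ref{vanishing} they lie in $\delta C^1_{(2)}$. So $\widehat\beta_2=0$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{integral}}\label{proofs}

Given $\eta>0$, take $\Y$ as in Proposition \ref{family}, and let $P_1,\dots,P_r$ be the stabilisers of a set of orbit representatives of leaves. These are infinite convex cocompact subgroups. The complex $C^*_{(2)}$ is the mapping cone of the restriction map from the $\ell^2$-cochains of $V^\Delta$ to those of $\bigsqcup_YY^\Delta$. In particular its Euler characteristic is
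\[\widehat\chi=\chi(G)-\sum_i\chi(P_i).\]
This is an alternating sum of reciprocals of orders of finite subgroups, so $\widehat\chi\in\frac1M\Z$. As $V$ is infinite we have $\widehat\beta_0=0$, and Corollary \ref{relative} gives $\widehat\beta_1=-\widehat\chi$. On the other hand $\widehat X$ is contractible, so $\widehat\beta_1=\dim\widehat\D-\dim\ell^2(V)$. Comparing with \eqref{dimD}, we find that $\bt_1(G)-\widehat\beta_1\leq\eta$.

The long sequence in reduced $\ell^2$-cohomology associated with the mapping cone is weakly exact \cite[Theorem 1.21]{luck}. Since $\bt_0(P_i)=0$ and $\widehat\beta_k=0$ for $k\geq2$, it yields
\begin{equation}\label{sequence}
\bt_1(G)=\widehat\beta_1+\sum_i\bt_1(P_i),\qquad \bt_k(G)=\sum_i\bt_k(P_i)\quad(k\geq2).
\end{equation}
In summary,
\begin{equation}\label{squeeze}
0\leq\sum_i\bt_1(P_i)=\bt_1(G)+\widehat\chi\leq\eta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{integral}]
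If $G$ is finite then $\bt_1(G)=0$. Otherwise \eqref{squeeze} shows that $\bt_1(G)$ is within $\eta$ of the discrete set $\frac1M\Z$, for every $\eta>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\eta<1/M$. By Theorem \ref{integral}, the number $\bt_1(G)+\widehat\chi$ in \eqref{squeeze} lies in $\frac1M\Z$, so it is zero. Hence $\bt_1(P_i)=0$ for all $i$, and (2) holds.

The first assertion of (3) is part of \eqref{sequence}. For the second, note that $C^*_c$ is the dual of a finite complex of finitely generated projective $\R G$-modules which computes the cohomology of the pair $(G,\{P_i\})$. The splitting in the proof of Corollary \ref{relative} shows that this cohomology vanishes in degrees at least $3$, with coefficients in any $\R G$-module.

For (1) we use a criterion of Genevois \cite{genevois}. If a family of convex subcomplexes of a uniformly locally finite CAT(0) cube complex satisfies conditions (1) and (2) of Proposition \ref{family}, then the graph obtained from the $1$-skeleton by coning them off is hyperbolic and fine. The group $G$ acts on this graph with finite edge stabilisers and finitely many orbits of edges. So $G$ is hyperbolic relative to the $P_i$, in the sense of \cite{bowditch}.

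For (4), let $H$ be an infinite subgroup which is neither virtually cyclic nor conjugate into any $P_i$. By (1) and the classification of convergence groups \cite{tukia}, $H$ is non-amenable and contains a loxodromic element $g$. No positive power of $g$ stabilises a leaf. After replacing $g$ by a power we may assume that it translates a geodesic line $L$ in the $1$-skeleton \cite{haglund}. If $L$ lay in a leaf $Y$, then infinitely many hyperplanes would cross both $Y$ and $gY$, forcing $gY=Y$. So Proposition \ref{family}(4) applies to $L$, and gives a Dirichlet function $\psi$ which is eventually $0$ along one end of $L$ and eventually $1$ along the other.

Fix $x\in L$. The function $h\mapsto\psi(hx)$ on $H$ differs from each of its right translates by an element of $\ell^2(H)$. It is not the sum of a constant and an element of $\ell^2(H)$, as we see by evaluating it on the powers of $g$. So $H^1(H,\ell^2H)\neq0$. Since $H$ is non-amenable, $\bt_1(H)>0$ by \cite[Corollary 2.4]{PT}. This proves (4).

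Finally we discard any $P_i$ which are virtually cyclic. This does not affect (1), by \cite[Theorem 2.40]{osinmemoir}. Nor does it affect (2), (3) or (4), because such a group has vanishing Euler characteristic and $\ell^2$-Betti numbers, and has cohomological dimension $1$ over $\R$. The remaining $P_i$ are one-ended, since a finitely generated group with infinitely many ends has positive first $\ell^2$-Betti number.
\end{proof}

\subsection{Square complexes and splittings}

\begin{proof}[Proof of Corollary \ref{squares}]
The group $G$ is torsion free, and we may assume that it is infinite. Then $\bt_0(G)=0$ and $\bt_2(G)=\chi(K)+\bt_1(G)$, so integrality follows from Theorem \ref{integral}.

Let $K_i$ be the quotient by $P_i$ of the convex subcomplex of $\widetilde K$ on which it acts cocompactly. The map $K_i\to K$ is a local isometry. As $\bt_0(P_i)=\bt_1(P_i)=0$, Theorem \ref{main}(3) gives
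\[\bt_2(G)=\sum_i\bt_2(P_i)=\sum_i\chi(K_i).\]
So if $\bt_2(G)>0$ we may take $K'$ to be one of the $K_i$.

Conversely, let $K'\to K$ be a local isometry as in the statement, and put $P=\pi_1(K')$. Then $\widetilde{K'}$ embeds in $\widetilde K$, and $\bt_2(P)\geq\chi(K')>0$. A non-zero square summable $2$-cycle on $\widetilde{K'}$ is also one on $\widetilde K$. There are no $3$-cells, so $\bt_2(G)>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{splitting}]
Write $b_k$ for the ordinary real Betti numbers of the pair $(G,\{P_i\})$. As $G$ is torsion free, Theorem \ref{main} gives $b_0-b_1+b_2=-\bt_1(G)$, so $b_1-b_0\geq\bt_1(G)$. In the exact sequence
\[0\to H^0(G,\{P_i\};\R)\to\R\to\R^r\to H^1(G,\{P_i\};\R)\to H^1(G;\R),\]
the image of the last map has dimension $b_1-b_0+1-r\geq\bt_1(G)+1-r\geq1$. So $G$ maps onto $\Z$. A finitely presented group which maps onto $\Z$ is an HNN extension with finitely generated associated subgroups; see for example \cite{osin}.
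\end{proof}

\subsection{Right-angled Coxeter groups}

\begin{proof}[Proof of Corollary \ref{coxeter}]
Let $X$ be the Davis complex, so that $V=W$ and each hyperplane is fixed pointwise by a reflection. Let $P$ be one of the subgroups of Theorem \ref{main}, and let $Y$ be the leaf which it stabilises. We show that $P$ is conjugate to a special subgroup.

Suppose that a hyperplane $\h$ is dual to infinitely many edges of $Y$. Then infinitely many hyperplanes cross both $\h$ and $Y$, and the reflection $\rho$ in $\h$ preserves each of them. They therefore cross $\rho Y$ as well, so $\rho Y=Y$ and $\rho\in P$.

Since $Y$ is one-ended, any other hyperplane crossing $Y$ bounds exactly one half-space which meets $Y$ in a finite set. Call these half-spaces \emph{small}. They fall into finitely many $P$-orbits, so each vertex of $Y$ lies in only finitely many of them. Suppose that $w\in Y$ lies in a small half-space, and choose one, $A$ say, with $A\cap Y$ minimal. By Proposition \ref{basics}(3), $w$ has a neighbour in $Y\setminus A$, and this neighbour lies in fewer small half-spaces. It follows that the set $Y_0$ of vertices of $Y$ lying in no small half-space is non-empty. It is convex and $P$-invariant, and the reflection in any hyperplane crossing it belongs to $P$.

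Take $w\in Y_0$ and let $T=\{s\in S:ws\in Y_0\}$. Then $wW_Tw^{-1}\leq P$, so this subgroup preserves $Y_0$. Hence each vertex $w'\in wW_T$ lies in $Y_0$, and its neighbours in $Y_0$ are exactly the vertices $w's$ with $s\in T$. As $Y_0$ is connected, $Y_0=wW_T$, and therefore $P=wW_Tw^{-1}$.

We may now assume that $P_i=W_{T_i}$. If $W_T$ is conjugate into $W_{T'}$ then $T\subseteq T'$, as one sees in the abelianisation. So, by Theorem \ref{main}(4), every $T$ with $W_T$ one-ended and $\bt_1(W_T)=0$ lies in some $T_i$. Distinct peripheral subgroups have finite intersection, so no $T_i$ contains another. The $T_i$ are thus exactly the maximal subsets in the statement, and the first formula is Theorem \ref{main}(2).

For the second formula, let $\mathcal Q$ be any family as in the statement, and form the $\ell^2$-Betti numbers of the pair $(W,\{W_T\}_{T\in\mathcal Q})$. They vanish outside degrees $1$ and $2$, so the first of them is at least $\sum_{T\in\mathcal Q}\chi(W_T)-\chi(W)$. It is at most $\bt_1(W)$ by the weakly exact sequence, since each $W_T$ is infinite. By Theorem \ref{main}, the family $\{T_i\}$ is allowed and attains equality.
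\end{proof}

\end{document}
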